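\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[width=15cm,height=21cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\KM}{K^{\mathsf M}}
\newcommand{\nm}[1]{\lVert #1\rVert}

\title{\bf The Bogomolov--Positselski conjecture\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Bogomolov--Positselski conjecture on maximal pro-$\ell$ Galois groups for every field of positive characteristic, by means of a rational Bass--Tate lemma for radical extensions.
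\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

A basic problem in Galois theory is to describe the maximal pro-$\ell$ quotient $G_F(\ell)$ of the absolute Galois group of a field $F$. Let
\[
\sqrt[\ell^\infty]{F}=F\bigl(x\in F^{\mathrm{sep}} : x^{\ell^s}\in F\text{ for some }s\bigr),
\]
where the prime $\ell$ is invertible in $F$. Kummer theory determines the Galois group of this extension. The Bogomolov--Positselski conjecture predicts that no relations remain above it: if $F$ contains $\mu_\ell$, and $\sqrt{-1}$ when $\ell=2$, then the maximal pro-$\ell$ Galois group of $\sqrt[\ell^\infty]{F}$ is free. See \cite[Conjecture 2]{Po} and \cite[Conjecture 1.1]{QW}. Bogomolov \cite{Bo} considered fields with an algebraically closed subfield, where the group in question is the commutator subgroup of $G_F(\ell)$. Positselski showed that the commutator subgroup need not be free for other fields, and he proposed the formulation above.

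In \cite{Po} the conjecture is proved for local and global fields, and it is deduced in general from a Koszulity hypothesis on Milnor $K$-theory. Quadrelli and Weigel \cite{QW} proved it for groups of elementary type. The recent proof of the elementary type conjecture \cite{ET} therefore covers all fields with $F^\times/\ell$ finite. See \cite{Fe} for further work on the conjecture. These results do not reach function fields of higher-dimensional varieties, for which $F^\times/\ell$ is infinite.

This paper settles the conjecture in positive characteristic. There is no hypothesis on the constants of $F$, on its transcendence degree, or on the size of $F^\times/\ell$.

\begin{theorem}\label{thm:free}
Let $F$ be a field of characteristic $p>0$, let $\ell\neq p$ be a prime, and set $K=\sqrt[\ell^\infty]{F}$. Then $\Br(K)$ has no $\ell$-torsion, and $G_K(\ell)$ is a free pro-$\ell$ group.
\end{theorem}

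In particular, the theorem applies to every finitely generated field over $\FF_p$. For such fields $K/F$ is in general not abelian, and one is not allowed to adjoin roots of the elements of $F(\mu_{\ell^\infty})$. We deduce Theorem \ref{thm:free} from the following statement, which treats radicals and constant field extensions together.

\begin{theorem}\label{thm:BT}
With $F$ and $K$ as above, let $F\subset E\subset K\overline{\FF}_p$ be an intermediate field. For every $n\geq1$, the product map
\[
\KM_{n-1}(F)\otimes E^\times\longrightarrow \KM_n(E)
\]
has torsion cokernel.
\end{theorem}

The classical lemma of Bass and Tate \cite{BT} gives surjectivity of this map when $[E:F]\leq3$, and when $[E:F]=\ell$ and $F$ has no proper extensions of degree prime to $\ell$. See \cite{Be} for refinements. Theorem \ref{thm:BT} has no restriction on the degree. It also bears on the question whether cyclic algebras generate the Brauer group \cite[\S3]{ABGV}.

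\begin{corollary}\label{cor:cyclic}
If $F$ contains the $\ZZ_\ell$-extension of $\FF_p$, then the $\ell$-primary part of $\Br(F)$ is generated by cyclic algebras.
\end{corollary}

Our argument uses the Frobenius map throughout and gives no information in characteristic zero. It also leaves open Positselski's stronger conjecture that $K$ has $\ell$-cohomological dimension at most one \cite[Conjecture 1]{Po}.
\vspace{0.1in}

The proof starts from the filtration of $K_2(F(\theta))$ by degrees of polynomials in $\theta$, due to Milnor, Bass and Tate \cite{Mi}, \cite{BT}. In the first degree $n$ where a symbol does not vanish, it gives characters of the fields $F[t]/(f)$ with $\deg f=n$. For a radical $\theta$, Frobenius makes each such character multiplicative for a second field structure on the same vector space. As in Levelt's description of hypergeometric groups \cite{BH}, the two multiplications differ by reflections. We study the resulting transvections through their ring of multipliers, a device from the theory of overgroups of tori \cite{Bor}, \cite{DK}. This shows that the character is supported on valuations at which Frobenius fixes the reduction of $f$ (Sections \ref{sec:trans} and \ref{sec:ram}). A comparison of different $f$ then produces a new symbol in degree $n-1$, which vanishes by induction (Section \ref{sec:res}). The use of norm forms to cut off functions on a space of valuations is borrowed from the theory of holomorphy rings \cite{Ro}.
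\vspace{0.1in}

The following notation is used in Sections \ref{sec:filt}--\ref{sec:res} and in the appendix.
\vspace{0.1in}

\begin{tabular}{l|l}
$F$, $\overline F$ & perfect field of characteristic $p$, algebraic closure\\
$m$, $\alpha$ & power of $\ell$ (possibly $1$), element of $\overline F$ with $a=\alpha^m\in F^\times$\\
$q$ & power of $p$ with $q>1$ and $q\equiv1\bmod m$\\
$V$, $W$ & polynomials in $F[t]$ of degree $<n$, of degree $<n-1$\\
$V_+$ & elements of $V$ with constant term zero\\
$x=x_0+x_+$ & decomposition of $x\in V=F\oplus V_+$\\
$\tau(x)$ & coefficient of $t^{n-1}$ in $x\in V$\\
$L_f$, $N$ & $F[t]/(f)$ for $f$ monic of degree $n$, its norm to $F$
\end{tabular}
\vspace{0.1in}

\noindent
We identify $L_f$ with $V$ as a vector space. A \emph{valuation} is a valuation of $\overline F$ of arbitrary rank, possibly trivial, and is written multiplicatively. A statement holds \emph{on} a set of valuations if it holds at each member. We use standard facts on valuations from \cite{EP} and on norms in Milnor $K$-theory from \cite{GS}.

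\section{The degree filtration}\label{sec:filt}

Define a ring automorphism of $F[t]$ by
\[
\varphi\Bigl(\sum c_it^i\Bigr)=\sum c_i^q\,\alpha^{(q-1)i}\,t^i .
\]
For $f$ monic, let $f^{(j)}$ be the monic scalar multiple of $\varphi^j(f)$, and put $\Delta_f=f^{(1)}-f$. A \emph{symbol} on a field $E\supset F$ will mean a bimultiplicative map $B\colon E^\times\times E^\times\to\QQ$ with $B(x,1-x)=0$ for $x\neq 0,1$ and $B(F^\times,E^\times)=0$. Symbols are alternating.

\begin{theorem}\label{thm:vanish}
Let $P\in F[t]$ be irreducible of degree $>n$, and let $B$ be a symbol on $F[t]/(P)$. Suppose that $B(\varphi x,y)=qB(x,y)$ for all nonzero polynomials $x,y$ of degree $\leq n$. Then $B(x,y)=0$ for all such $x,y$.
\end{theorem}

The proof is by induction on $n$ and ends in Section \ref{sec:res}. The case $n=0$ is trivial. Assume the theorem for $n-1$, for all $P$, $B$ and $q$. Then $B$ vanishes on pairs of nonzero elements of $V$. For $f$ monic of degree $n$ and $0\neq x\in V$, put $\chi_f(x)=B(x,f)$.

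\begin{definition}
Let $f$ be monic and irreducible of degree $n$. A \emph{Frobenius character} modulo $f$ is a homomorphism $\chi\colon L_f^\times/F^\times\to\QQ$ with $\chi(\varphi x)=q\chi(x)$ for all $0\neq x\in V$.
\end{definition}

\begin{lemma}\label{lem:relations}
If $f$ is reducible then $\chi_f=0$. Otherwise $\chi_f$ is a Frobenius character. For distinct monic $f,g$ of degree $n$ we have
\begin{equation}\label{eq:top}
B(f,g)=\chi_g(f-g)-\chi_f(f-g).
\end{equation}
If also $f^{(j)}\neq g$, then
\begin{equation}\label{eq:twist}
\chi_g(f^{(j)}-g)-\chi_g(f^{(j)}-g^{(j)})=q^j\bigl(\chi_f(f^{(j)}-g)-\chi_f(f-g)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from bimultiplicativity. Let $f$ be irreducible and write $xy=hf+e$ with $x,y,h,e\in V$. If $h\neq0$, the Steinberg relation gives $B(xy/e,hf/e)=0$, so $\chi_f(e)=\chi_f(x)+\chi_f(y)$. For $h=0$ this is clear. Equation \eqref{eq:top} is the relation $B((f-g)/f,g/f)=0$. To get \eqref{eq:twist}, insert \eqref{eq:top} into $B(f^{(j)},g)=q^jB(f,g)$, and use $\chi_{f^{(j)}}=q^j\chi_f$ and $\chi_g\circ\varphi^j=q^j\chi_g$.
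\end{proof}

By \eqref{eq:top} it suffices to show that every $\chi_f$ vanishes. This is clear for $n=1$, so let $n\geq2$. After replacing $\varphi$ by a power, we assume from now on that
\begin{equation}\label{eq:q}
q>n+3,\qquad q\equiv1\bmod mk\quad\text{for all }k\leq n\text{ prime to }p.
\end{equation}

For a valuation $v=|\cdot|$ and $f$ monic of degree $n$, put
\[
r=|\alpha|,\qquad \Bigl\lVert\sum c_it^i\Bigr\rVert=\max_i|c_i|r^i,\qquad \delta_f=\nm{\Delta_f}/r^n .
\]
Then $\nm{\varphi x}=\nm x^q$. For nonzero $x,y\in V$, write $x\sim y$ at $v$ if $\nm{x-\lambda y}<\nm x$ for some $\lambda\in F$. This equivalence relation is preserved by $\varphi$, and $x\sim1$ means $\nm{x_+}<\nm x$.

\begin{definition}
Let $X_f$ be the set of valuations for which $\nm f=r^n$ and $\nm\cdot$ is multiplicative on $L_f$. Put
\[
Y_f=\{v\in X_f:\delta_f<1\},\qquad R_f=\{v\in X_f: r\notin|F^\times|\}.
\]
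\end{definition}

These sets are empty if $f$ is reducible. On $X_f$, the relation $\sim$ is compatible with products in $L_f$.

\begin{lemma}\label{lem:gauss}
Let $f,g$ be monic of degree $n$, and fix a valuation $v$.
\begin{enumerate}[(i)]
\item If $\nm f=r^n$, reduction modulo $f$ does not increase norms. If moreover $\nm{f-g}<r^n$, the products of nonzero $x,y\in V$ in $L_f$ and in $L_g$ differ by less than $\nm x\nm y$. In that case $v\in X_f$ if and only if $v\in X_g$, and likewise for $Y_f$ and $Y_g$.
\item Suppose $\nm f=r^n$, and let $u$ be a root of $f$. Then $v\in X_f$ if and only if $|x(u)|=\nm x$ for all $x\in V$. In that case $|N(x)|=\nm x^n$ and $|f(0)|=r^n$, and $|N(x)-N(y)|\leq\nm{x-y}$ whenever $\nm x,\nm y\leq1$.
\item If $\delta_f<1$, there is $f^\infty\in\overline F[t]$ with $\alpha^{-n}f^\infty(\alpha t)\in\FF_q[t]$ and $\nm{f^{(j)}-f^\infty}=\delta_f^{q^j}r^n$ for all $j\geq0$.
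\item If $v\in Y_f$ and $n!$ divides $j$, then $\varphi^j(x)\sim x^{q^j}$ for all $x\in L_f^\times$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from division with remainder. In (ii), every root satisfies $|x(u)|\leq\nm x$. If $v\in X_f$, apply this also to $1/x$ to get equality. The converse is clear, and the other claims follow from $N(x)=\prod_u x(u)$.

For (iii), note that passing from $f$ to $f^{(1)}$ raises the coefficients of $\alpha^{-n}f(\alpha t)$ to the $q$th power. For (iv), part (iii) gives $\xi\in\FF_{q^{n!}}$ with $|u-\alpha\xi|<r$, and $(\varphi^jx)(\alpha\xi)=x(\alpha\xi)^{q^j}$. Now use (ii).
\end{proof}

We often replace $x\in L_f^\times$ by $x^n/N(x)$. This element has $N=1$, so its Gauss norm is $1$ on $X_f$. It differs from $1$ by an element of Gauss norm $<1$ wherever $x\sim1$.

\section{Transvections}\label{sec:trans}

In this section $\chi$ is any Frobenius character modulo $f$, and products of elements of $V$ are taken in $L_f$. Our aim is a first bound on the support of $\chi$.

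\begin{proposition}\label{prop:weak}
If $x\sim1$ on $Y_f\cup R_f$, then $\chi(x)=0$.
\end{proposition}

If $\Delta_f=0$, the trivial valuation lies in $Y_f$ and the claim is obvious. So assume $\Delta_f\neq0$. For $\gamma\in V$ let $T_\gamma(x)=x+\tau(x)\gamma$. Then
\begin{equation}\label{eq:comp}
T_\gamma T_{\gamma'}=T_{\gamma+\gamma'+\tau(\gamma')\gamma}.
\end{equation}
Let $\Gamma$ be the set of $\gamma$ such that $T_\gamma$ is invertible and preserves $\chi$. Put
\[
A=\Gamma\cap W,\qquad J=A\cap F,\qquad S=\{\lambda\in F:\lambda J\subset J\}.
\]
Thus $A$ and $J$ are additive groups, and $S$ is a subring of $F$. For $b\in F$ put
\[
\rho_b=\frac{f(b)}{f^{(1)}(b)},\qquad \gamma_b=\frac{\rho_bf^{(1)}-f}{t-b}\in V .
\]
Then $\tau(\gamma_b)=\rho_b-1$, and $\gamma_b=\rho_b\Delta_f/(t-b)$ in $L_f$. For $x\in V$, the quotient $x/(t-b)$ in $L_f$ is the polynomial $(x-x(b)f/f(b))/(t-b)$. Hence
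\begin{equation}\label{eq:eval}
\tau\bigl(x/(t-b)\bigr)=-x(b)/f(b).
\end{equation}

\begin{lemma}\label{lem:net}
\begin{enumerate}[(i)]
\item The map $\varphi_*=\alpha^{(q-1)(1-n)}\varphi$ is a bijection of $A$, and $S$ is closed under $q$th roots.
\item For $b,b'\in F$ we have $\gamma_b\in\Gamma$, $\rho_b\in S^\times$, and $(\rho_{b'}-1)\gamma_b-(\rho_b-1)\gamma_{b'}\in A$.
\item For $\gamma,\gamma'\in\Gamma$, $w\in A$ and $0\neq z\in W$, we have $\tau(\gamma w/z)z\in A$ and $\tau(\gamma/z)\tau(\gamma'z)\in S$.
\item If $n=2$, then $\lambda(\lambda-1)s^2/f(b)\in S$ for all $\lambda\in S$, $s\in J$ and $b\in F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from $\varphi T_w\varphi^{-1}=T_{\varphi_*w}$.

Since $\varphi\colon L_f\to L_{f^{(1)}}$ is a ring isomorphism, $\chi$ is also multiplicative modulo $f^{(1)}$. Multiplication by $t-b$ modulo $f$, followed by division by $t-b$ modulo $f^{(1)}$, therefore preserves $\chi$. This map is $T_{\gamma_b}$. It conjugates $T_w$ to $T_{w/\rho_b}$ for $w\in W$, so $\rho_b\in S^\times$. Comparing $T_{\gamma_b}T_{\gamma_{b'}}$ with $T_{\gamma_{b'}}T_{\gamma_b}$ by \eqref{eq:comp} completes (ii).

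For (iii), conjugate $T_\gamma$ by multiplication with $z/\gamma$, where we may assume $\gamma\neq0$. The result $R(x)=x+\tau(\gamma x/z)z$ preserves both $\chi$ and $\tau$. Hence $RT_wR^{-1}=T_{Rw}$ preserves $\chi$, and $Rw-w\in A$. Apply this to $w\in J$, and then again with $z=1$, to get the second claim.

If $n=2$, then $T_s$ is the substitution $t\mapsto t+s$. So $\chi$ is multiplicative modulo $f(t+s)$, and the proof of (ii) shows $f(b+s)/f(b)\in S$. Thus $\varepsilon_s=(sf'(b)+s^2)/f(b)\in S$, where $f'$ is the derivative. The element in (iv) is $\varepsilon_{\lambda s}-\lambda\varepsilon_s$.
\end{proof}

For $0\leq i\leq n-2$ define the $S$-module $J_i=\sum_{b\in F}\tau(\gamma_bt^{-i})J$. Lemma \ref{lem:net}(iii) gives $J_it^i\subset A$. Call $\nm w/r^{n-1}$ the \emph{size} of $w\in W$. The map $\varphi_*$ raises sizes to the $q$th power.

Consider the following conditions on a valuation:
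\[
\text{(R) }\ r\notin|F^\times|,\qquad \text{(C) }\ \delta_f<1,\qquad \text{(T) all elements of $J$ have size $<1$.}
\]
Each condition passes from a valuation to its refinements. Call $v$ \emph{reduced} if $|S|\leq1$ and no proper coarsening of $v$ satisfies any of the three conditions.

\begin{lemma}\label{lem:reduced}
Every reduced valuation lies in $X_f$.
\end{lemma}

\begin{proof}
The trivial valuation lies in $X_f$, so let $v$ be nontrivial. Let $\omega>1$ be any value. Coarsening by the convex subgroup generated by $\omega$ destroys all three conditions. So there is an integer $M$ such that $\delta_f\geq\omega^{-M}$, some element of $J$ has size $\geq\omega^{-M}$, and the coset $|F^\times|/r$ meets $[\omega^{-M},\omega^M]$.

This coset is closed under $q$th roots. The group $|F^\times|$ is $p$-divisible and contains a power of $\omega$. It follows that $|b|/r$ takes infinitely many values between $1$ and $\omega$ as $b$ ranges over $F$. We can therefore choose $b$ in this range with $|b|$ different from the absolute values of the roots of any given nonzero polynomials. Each such polynomial $x$ then satisfies $|x(b)|\geq\nm x$.

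\emph{Step 1: $\nm f=|f(0)|=r^n$.} Let $re_1,\dots,re_n$ be the absolute values of the roots of $f$. Those of $f^{(1)}$ are $re_i^q$. If $\max e_i>1$, choose $b$ as above with $\omega=\max e_i$. Then $|f^{(1)}(b)|>|f(b)|$, contradicting $\rho_b\in S^\times$. So all $e_i\leq1$, and $|\rho_0|=1$ forces all $e_i=1$. In particular, $\nm\cdot$ is submultiplicative on $L_f$, and multiplication by $t$ scales it by $r$.

\emph{Step 2: for every $\omega>1$ and $0\leq i\leq n-2$, some element of $A\cap Ft^i$ has size $>\omega^{-1}$.} Apply \eqref{eq:eval} to $x=\Delta_ft^{-i}$, with $b$ as above. This gives $|\tau(\gamma_bt^{-i})|r^i\geq\delta_f\omega^{-n}$. So $J_it^i$ contains an element of size $\geq\omega^{-2M-n}$. Now apply a high power of $\varphi_*^{-1}$.

\emph{Step 3: two estimates.} Suppose $n\geq3$. The linear forms $\tau(t^ix)$, for $0\leq i\leq n-2$, are unitriangular in the coefficients of $x_+$. By Step 1,
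\[
\nm{x_+}=\max_{0\leq i\leq n-2}|\tau(t^ix)|\,r^{n-1-i}.
\]
Use the elements from Step 2 as $\gamma,\gamma'$ in Lemma \ref{lem:net}(iii). Since $\omega>1$ is arbitrary and the value group is divisible, we obtain
\begin{equation}\label{eq:plus}
\nm{y_+}\,\nm{(1/y)_+}\leq1\qquad\text{for }0\neq y\in W.
\end{equation}
Suppose $n=2$. For $b'$ as above, $|\rho_{b'}-1|\geq\delta_f\omega^{-2}$. So a high $q$-power root $\lambda\in S$ of $\rho_{b'}$ has $|\lambda|=1$ and $|\lambda-1|>\omega^{-1}$. Step 2 and Lemma \ref{lem:net}(iv) then give $|f(b)|\geq r^2$ for all $b\in F$.

\emph{Step 4.} Suppose $v\notin X_f$, and let $u$ be a root of $f$. Choose $z\in V$ of minimal degree with $|z(u)|<\nm z$. Then $\deg z\geq1$. By minimality, the leading term of $z$ has norm $\nm z$. Division with remainder gives $f=zh+e$, where $\nm z\nm h=r^n$ and the leading term of $h$ has norm $\nm h$. Since $\deg e<\deg z$, we have $\nm e=|e(u)|=|z(u)h(u)|<r^n$.

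For $n=2$, the constant $e$ is a value $f(b)$, contradicting Step 3. For $n\geq3$, write $\{z,h\}=\{y,y'\}$ with $1\leq\deg y\leq n-2$. Then $\nm{y_+}=\nm y$. By \eqref{eq:plus}, the element $(1/y)_0\,y=1-(1/y)_+\,y$ has norm $\leq1$. Hence $\nm{1/y}\leq1/\nm y$. Now $y'=-e/y$ gives $\nm y\nm{y'}\leq\nm e<r^n$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:good}
Let $v$ be reduced and satisfy neither {\rm(R)} nor {\rm(C)}. Let $O\subset F$ be its valuation ring and $\mathfrak p$ its center on $S$. Then $S_{\mathfrak p}=O$, and $J$ and all $J_it^i$ contain elements of size $1$. In particular {\rm(T)} fails.
\end{lemma}

\begin{proof}
Rescaling $t$ and $\alpha$ by an element of $F^\times$, we may assume $r=1$. We have $v\in X_f$ and $\delta_f=1$. The residue field of $O$ has more than $n+1$ elements, for otherwise \eqref{eq:q} would give $\delta_f<1$. So every $x\in V$ of norm $1$ takes a unit value on $O$. Moreover $|f(b)|=|N(t-b)|=1$ for all $b\in O$. By \eqref{eq:eval}, for every $x$ of norm $1$ there is $b\in O$ such that $\tau(\gamma_bx)$ is a unit.

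Choose $b,b'\in O$ such that $b-b'$ and $\rho_{b'}-1$ are units. The element $w\in A$ of Lemma \ref{lem:net}(ii) equals $\Delta_f\,l/((t-b)(t-b'))$. Here $l\in O[t]$ has degree $\leq1$, and $l(b)=(\rho_{b'}-1)\rho_b(b-b')$ is a unit. So $\nm w=1$. By Lemma \ref{lem:net}(iii) with $z=1$, the group $J$ contains a unit. Hence each $J_i$ contains a unit $s_i$.

Let $n\geq3$ and $b\in O$. Apply Lemma \ref{lem:net}(iii) with $z=t-b$, $\gamma'=s_{n-2}t^{n-2}$, and $\gamma=s_0$ or $\gamma=s_1t$. This puts both $s_0s_{n-2}/f(b)$ and $s_1s_{n-2}b/f(b)$ in $S$. The first is a unit of $O$, so $s_1b/s_0\in S_{\mathfrak p}$. Thus $O=S_{\mathfrak p}$.

Let $n=2$ and put $\lambda=\rho_{b'}$. Lemma \ref{lem:net}(iv) shows that $k(b)=f(b)/f(0)-1$ lies in $S_{\mathfrak p}$ for all $b\in O$. Since $k(\lambda b)-\lambda k(b)=\lambda(\lambda-1)b^2/f(0)$, we get $b^2/f(0)\in S_{\mathfrak p}$. Squares generate $O$ additively; for $p=2$ this holds because $F$ is perfect. Again $O=S_{\mathfrak p}$.
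\end{proof}

\begin{lemma}\label{lem:lattice}
If $w\in W$ has size $\leq1$ on $X_f$ and size $<1$ on $Y_f\cup R_f$, then $w\in A$.
\end{lemma}

\begin{proof}
Let $v$ be a valuation with $|S|\leq1$. If it satisfies none of (R), (C), (T), call it \emph{good}. A good valuation is reduced, so Lemmas \ref{lem:reduced} and \ref{lem:good} apply to it. If $v$ is not good, it has a coarsest coarsening $v_0$ satisfying one of the conditions, since each condition survives a union of convex subgroups. Then $v_0$ is reduced, and the two lemmas show $v_0\in Y_f\cup R_f$.

We may assume $w=ct^i$. Put $y=c^ma^{i+1-n}\in F$, so that $|y|$ is the $m$th power of the size of $w$. Then $|y|\leq1$ at the good valuations, and $|y|<1$ at all others with $|S|\leq1$. Hence $S'=S[y]$ is finite over $S$.

By Lemma \ref{lem:good}, the ideal $\mathfrak c=\{s\in S:scS'\subset J_i\}$ lies in the center of no good valuation. So every prime of $S'$ containing $\mathfrak c$ contains $y$. It follows that $cy^k\in J_i$ for all large $k$. Therefore $\varphi_*^j(w)=cy^{(q^j-1)/m}t^i$ lies in $A$ for large $j$, and so does $w$.
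\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weak}]
We may assume $N(x)=1$. By Lemma \ref{lem:unit}, $\varphi(x)/x$ is a scalar multiple of an element $1+e$ with $\nm e=\nm{e_+}\leq1$ on $X_f$. On $Y_f\cup R_f$ we have $1+e\sim1$, so $\nm e<1$. Since $\chi(1+e)=(q-1)\chi(x)$, it suffices to prove $\chi(1+e)=0$. We may assume $e\neq0$.

Put $\sigma(z)=\tau(t^{n-1}z)$, so that $\sigma(1)=1$ and $|\sigma(z)|\leq\nm z$ on $X_f$. Let
\[
y=1/e-\sigma(1/e),\qquad w=t^{n-1}\bigl(1/y-\sigma(1/y)\bigr)\in W .
\]
On $X_f$ we have $1/e\not\sim1$, hence $\nm y=1/\nm e$, and $w$ has size $\leq\nm e$. Lemma \ref{lem:lattice} gives $w\in A$. Furthermore $\tau(w/e)=\tau(wy)=1$, because $\sigma(y)=0$. Thus $T_w(w/e)=(1+e)w/e$, which shows $\chi(1+e)=0$.
\end{proof}

\section{Ramified valuations}\label{sec:ram}

At a valuation in $R_f$, the polynomial $f$ is close to a polynomial in $t^\ell$. This allows us to remove $R_f$ from Proposition \ref{prop:weak}.

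\begin{proposition}\label{prop:support}
Let $\chi$ be a Frobenius character modulo $f$. If $x\sim1$ on $Y_f$, then $\chi(x)=0$.
\end{proposition}

\begin{proof}
We use induction on $\deg f$, allowing $m$ and $\alpha$ to vary subject to \eqref{eq:q}. By Proposition \ref{prop:weak} we may assume $R_f\not\subset Y_f$. On $R_f$, the order of $r$ modulo $|F^\times|$ is a nontrivial power of $\ell$. Hence $\ell$ divides $m$ and $n$, and nonzero monomials whose exponents are incongruent modulo $\ell$ have different norms there.

Let $g$ be the sum of the terms of $f$ that lie in $F[t^\ell]$. Split $Y_f\cup R_f$ into the set $Z_1$ where $\nm{f-g}<r^n$ and its complement $Z_2$. Then $R_f\subset Z_1$ and $Z_2\subset Y_f$.

\emph{Step 1: removing $Z_2$.} Put $\eta=N((f-g)/f(0))^{q-1}$. Then $|\eta|<1$ on $Z_1$. On $Z_2$, the element $N((f-g)/f(0))$ is a unit with residue in $\FF_q$ by Lemma \ref{lem:gauss}(iii), so $|\eta-1|<1$. For $y\in L_f^\times$ put
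\[
\tilde y=\eta y^n/N(y)+1-\eta .
\]
Then $\tilde y\sim1$ on $Z_1$ and $\tilde y\sim y^n$ on $Z_2$. By Lemma \ref{lem:gauss}(i), applied on $Z_2$ to $f$ and $f^{(1)}$, we have $\varphi(\tilde y)\sim\widetilde{\varphi y}$ on both sets. Proposition \ref{prop:weak} now shows that
\[
\psi(y)=\chi(y)-\chi(\tilde y)/n
\]
is a Frobenius character which depends only on the $\sim$-classes of $y$ on $Z_1$. It also shows $\psi(x)=\chi(x)$.

\emph{Step 2: passing to $t^\ell$.} Replace $x$ by $x^n/N(x)$, and then discard its terms outside $F[t^\ell]$. The discarded terms have norm $<1$ on $R_f$ and on $Y_f$. So it suffices to prove $\psi(x)=0$ for $x\in V\cap F[t^\ell]$ with $x\sim1$ on $Z_1\cap Y_f$. This is trivial if $n_1=n/\ell$ equals $1$, so let $n_1\geq2$.

Regard $g$ as a polynomial of degree $n_1$ in the variable $t^\ell$, with $(m/\ell,\alpha^\ell)$ in place of $(m,\alpha)$. Define $L_g$, $X_g$, $Y_g$ and the norm $N_1$ accordingly. By Lemma \ref{lem:gauss}(i), $Z_1\subset X_g$, and $\psi$ restricts to a Frobenius character modulo $g$. We now compute in $L_g$, and may assume $N_1(x)=1$. By induction, it suffices to find $y\in L_g^\times$ with $y\sim x^{n_1}$ on $Z_1$ and $y\sim1$ on $Y_g$.

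\emph{Step 3: a compactness argument.} Let $C=\{v\in Y_g:\nm{x_+}=1\}$. We claim that each $v\in C$ admits $\eta_v\in F$ with $|\eta_v|<1$ on $R_f$ and $|\eta_v|\geq1$ at $v$. If $r=|b|$ at $v$ for some $b\in F$, take $ab^m/(a+b^m)^2$. If some term $ct^i$ of $f-g$ has norm $\geq r^n$ at $v$, take $c^m/a^{n-i}$.

In the remaining case, every nonzero element of $V$ is, up to a term of smaller norm, of the form $t^iy$ with $0\leq i<\ell$ and $y\in L_g$. Since $v\in Y_g$ and $\nm{f-g}<r^n$, this implies $v\in Y_f\cap Z_1$. But $x\sim1$ there, so this case does not occur.

The space of valuations is compact for the topology in which the sets $\{|c|\leq|c'|\}$ are open and closed, and $C$ is closed in it. So finitely many elements $\eta_1,\dots,\eta_k$ suffice for all of $C$. Put
\[
\varpi=N_1\bigl(\Delta_g/g(0)\bigr),\qquad h=\prod_{i=1}^kN_1(1+\eta_ix_+/\varpi)^{-1},\qquad y=1+h(x^{n_1}-1).
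\]
Here $|\varpi|=1$ on $R_f\smallsetminus Y_f$, so $\varpi\neq0$. Also $|\varpi|<1$ on $Y_g$, and $|h|\leq1$ on $X_g$. There are three cases.
\begin{itemize}
\item On $R_f\smallsetminus Y_f$ we have $|h-1|<1$, so $y\sim x^{n_1}$.
\item On $Z_1\cap Y_f$ and on $Y_g\smallsetminus C$ we have $\nm{x^{n_1}-1}<1$, so $y\sim1\sim x^{n_1}$.
\item On $C$ we have $|h|<1$, so $y\sim1$.
\end{itemize}
Thus $y$ has the required properties.
\end{proof}

\section{The residual symbol}\label{sec:res}

We return to the characters $\chi_f$ attached to $B$. For a nonempty set $Z\subset Y_f$, put
\[
G(Z)=\bigl(L_f^\times/\{x:x\sim1\text{ on }Z\}\bigr)\otimes\QQ,
\]
and write $[x]$ for the class of $x$. Let $G_f(Z)$ be the subspace spanned by the $[x]$ with $x\sim1$ on $Y_f\smallsetminus Z$. By Proposition \ref{prop:support}, the values of $\chi_f$ on these $x$ define a linear form $\chi_f^Z$ on $G_f(Z)$. For $Z=Y_f$ we simply write $\chi_f$.

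Given distinct monic $f,g$ of degree $n$, let
\[
Z(f,g)=\{v\in Y_f:\nm{f-g}<r^n\}.
\]
By Lemma \ref{lem:gauss}(i), this set and the space $G(Z(f,g))$ do not change when $f$ and $g$ are interchanged. Call $f$ and $g$ \emph{comparable} if $Z(f,g)$ is nonempty and, for some integer $M$, we have $0<\delta_f^M\leq\delta_g$ and $0<\delta_g^M\leq\delta_f$ on it.

\begin{lemma}\label{lem:pair}
Let $f,g$ be comparable and $Z=Z(f,g)$. Then $[\Delta_f]$, $[\Delta_g]$ and $[f-g]$ lie in $G_f(Z)\cap G_g(Z)$, and
\begin{align}
\chi_f^Z[\Delta_g]&=-\chi_g^Z[\Delta_f],\label{eq:anti}\\
\chi_g^Z[f-g]&=\chi_f^Z[f-g]-\chi_f^Z[\Delta_g].\label{eq:three}
\end{align}
\end{lemma}

\begin{proof}
Let $j$ be a large multiple of $n!$. On $Z$, Lemma \ref{lem:gauss}(iii) and (iv) give
\[
f^{(j)}-g\sim\Delta_g,\qquad f^{(j)}-g^{(j)}\sim(f-g)^{q^j}.
\]
On $Y_g\smallsetminus Z$ we have $\nm{f^{(j)}-g^{(j)}}\geq r^n>\nm{g^{(j)}-g}$, so $f^{(j)}-g\sim f^{(j)}-g^{(j)}$. Likewise $f^{(j)}-g\sim f-g$ on $Y_f\smallsetminus Z$. Hence both sides of
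\[
\chi_g^Z\bigl([\Delta_g]-q^j[f-g]\bigr)=q^j\chi_f^Z\bigl([\Delta_g]-[f-g]\bigr)
\]
are defined, and they are equal by \eqref{eq:twist}.

Two different values of $j$ show that $[\Delta_g]$ and $[f-g]$ lie in $G_g(Z)$, and that $\chi_g^Z[f-g]=\chi_f^Z([f-g]-[\Delta_g])$. Together with the same statements for $(g,f)$, this proves the first claim and \eqref{eq:three}. Adding \eqref{eq:three} to its counterpart for $(g,f)$ gives \eqref{eq:anti}.
\end{proof}

For $f(0)\neq0$ put
\[
\pi_f=\Delta_f(0)/f(0)=\bigl(f(0)/\alpha^n\bigr)^{q-1}-1\in F.
\]
Then $|\pi_f|\leq\delta_f<1$ on $Y_f$. Call $f$ \emph{standard} if $Y_f$ is nonempty and $\delta_f=|\pi_f|\neq0$ on $Y_f$.

Let $X_*$ be the union of the sets $Y_g$ over all monic $g$ of degree $n$. Lemma \ref{lem:form} provides a form $N_*\colon V\to F$ of degree $d\geq2$ with $|N_*(x)|=\nm x^d$ on $X_*$. For $\varpi\in F^\times$ with $|\varpi|<1$ on $Y_f$, put
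\[
D(f,\varpi)=\{1+y: y\in V_+,\ \nm y\leq1\text{ on }Y_f,\ \nm y\leq|\varpi|^{-1}\text{ on }X_*\}.
\]
By Lemma \ref{lem:span}, this set spans $G(Y_f)$.

Until Corollary \ref{cor:standard}, fix a standard polynomial $f$, and write $Y=Y_f$ and $\pi=\pi_f$. Call $x\in L_f^\times$ \emph{bounded} if $|\pi|^M\leq\nm x\leq|\pi|^{-M}$ on $Y$ for some integer $M$.

\begin{lemma}\label{lem:beta}
There is an alternating bilinear form $\beta$ on $G(Y)$ such that $\chi_f=\beta(\Delta_f,\cdot)$, and $\beta(x,1-x)=0$ for all bounded $x\neq1$.
\end{lemma}

\begin{proof}
For $x$ bounded and $j$ large, put
\[
g_{j,x}=f^{(j+1)}+\bigl(f^{(j)}(0)-f^{(j+1)}(0)\bigr)x=f^{(j+1)}-f^{(j)}(0)\pi^{q^j}x .
\]
Write $g=g_{j,x}$. Since $f$ is standard, Lemma \ref{lem:gauss} shows that $Y\subset Y_g$, and that on $Y$
\begin{equation}\label{eq:gjx}
\nm{g-f}<r^n,\qquad \delta_g=|\pi|^{q^j}\nm x,\qquad \Delta_g\sim x .
\end{equation}

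If $x\in D=D(f,\pi)$, then $Y_g=Y$. Indeed $g(0)=f^{(j)}(0)$, so $\pi_g=\pi^{q^j}$. At $v\in Y_g$ we therefore have $|\pi|<1$ and $|f^{(j)}(0)|=r^n$. Since $v\in X_*$, it follows that $\nm{g-f^{(j+1)}}\leq|\pi|^{q^j-1}r^n<r^n$. So $v\in Y_{f^{(j+1)}}=Y$.

For $x,x'\in D$ and distinct large $j,j'$, equation \eqref{eq:anti} now gives
\[
\chi_{g_{j,x}}(x')=-\chi_{g_{j',x'}}(x).
\]
The left side is linear in $[x']$, the right side is linear in $[x]$, and $D$ spans $G(Y)$. Hence there is an alternating form $\beta$ with $\chi_{g_{j,x}}=\beta(x,\cdot)$ for all $x\in D$ and all large $j$.

Let $g$ be either $f$, or $g_{j,x}$ for an arbitrary bounded $x$. Apply Lemma \ref{lem:pair} to $g$ and $g_{j',x'}$, with $x'$ running through $D$. The relevant set $Z$ is $Y$. We obtain $G_g(Y)=G(Y)$ and $\chi_g^Y=\beta(\Delta_g,\cdot)$. This proves the first claim.

Finally apply \eqref{eq:three} to the pair $(g_{j,1},g_{j,x})$. Their difference is a scalar multiple of $1-x$, and $\chi_{g_{j,1}}=\beta(1,\cdot)=0$. Hence $\beta(x,1-x)=0$.
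\end{proof}

The next three lemmas remove the boundedness condition.

\begin{lemma}\label{lem:disjoint}
Let $x,s\in L_f^\times$ with $N(x)=1$. Suppose $s\sim1$ at every $v\in Y$ with $\nm{x_+}\geq|\pi|^{1/5}$. Then $\beta(x,s)=0$.
\end{lemma}

\begin{proof}
Put $s_1=s^n/N(s)$, $h=N(1+x_+/\pi^{1/q})$ and $e=1+(h-1)x^n/s_1$. Recall that $q>5$. Let $v\in Y$.

If $\nm{x_+}>|\pi|^{1/q}$, then $1<|h|\leq|\pi|^{-n}$ and $s_1\sim1$. So $\nm e=|h|$ and $e\sim x^n$. If $\nm{x_+}\leq|\pi|^{1/q}$, then $|h|=1$, and
\[
e-h=(h-1)(x^n/s_1-1)
\]
has norm $<1$. Indeed, the first factor is small if the inequality is strict, and the second is small in the case of equality. So $\nm e=1$ and $e\sim1\sim x^n$.

Thus $e$ is bounded and $[e]=n[x]$. If $h=1$, then $[x]=0$. Otherwise
\[
0=\beta(e,1-e)=\beta(x^n,x^n/s_1)=-n^2\beta(x,s).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:powers}
If $c\in L_f^\times$, $n^2$ divides $M$, and $c^M\neq1$, then $\beta(c,1-c^M)=0$.
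\end{lemma}

\begin{proof}
Write $C=c^M=\lambda^nx$, where $\lambda=N(c)^{M/n^2}$ and $N(x)=1$. We may assume $z=x_+\neq0$. Put
\[
\lambda'=\frac{N(\pi+\lambda z)}{N(1+\pi\lambda z)\,N(\pi+z)},\qquad C'=\lambda'x .
\]
On $Y$ we have
\[
|\lambda'|^{1/n}=\frac{\max(|\pi|,|\lambda|\nm z)}{\max(1,|\pi\lambda|\nm z)\,\max(|\pi|,\nm z)} .
\]
This lies between $|\pi|$ and $|\pi|^{-2}$, so $C'$ is bounded. We claim that $1-C'\sim1-C$ at every $v\in Y$ with $\nm z\geq|\pi|^{1/5}$.

If $|\lambda|<|\pi|^{1/2}$, both $C$ and $C'$ have norm $<1$. If $|\lambda|>|\pi|^{-1/2}$, both have norm $>1$, and $1-C\sim x\sim1-C'$. In the remaining range, Lemma \ref{lem:gauss}(ii) gives $|\lambda'/\lambda^n-1|\leq|\pi|^{3/10}<\nm z$. Hence $\nm{C-C'}<|\lambda|^n\nm z\leq\nm{1-C}$. This proves the claim.

Lemmas \ref{lem:disjoint} and \ref{lem:beta} now give $\beta(x,1-C)=\beta(x,1-C')=0$.
\end{proof}

\begin{lemma}\label{lem:steinberg}
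The form $\beta$ defines a symbol on $L_f$.
\end{lemma}

\begin{proof}
We must show $\beta(c,c-1)=0$ for $c\neq0,1$. This is clear if $c$ is a root of unity, so let $c$ be transcendental over $\FF_p$. Choose a power $Q>1$ of $p$ such that $n^2$ divides $p^i(Q-1)$ for some $i$. Lemma \ref{lem:powers} gives $\beta(c,1-c^{Q-1})=0$, that is,
\[
\beta(c,c^Q-c)=0.
\]
Apply this identity also to $c-1$ and to $c/(c-1)$. We get
\[
\beta(c-1,c^Q-c)=0,\qquad \beta\Bigl(\frac c{c-1},\frac{c^Q-c}{(c-1)^{Q+1}}\Bigr)=0 .
\]
The three equations together give $(Q+1)\beta(c,c-1)=0$.
\end{proof}

\begin{corollary}\label{cor:standard}
If $f$ is standard, then $\chi_f=0$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:gauss}(iv), $\beta(\varphi^{n!}x,y)=q^{n!}\beta(x,y)$ for all nonzero polynomials of degree $\leq n-1$. The induction hypothesis of Theorem \ref{thm:vanish}, with $P=f$, gives $\beta=0$. Now use Lemma \ref{lem:beta}.
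\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:vanish}]
Let $f$ be any monic irreducible polynomial of degree $n$. If $Y_f$ is empty, then $\chi_f=0$ by Proposition \ref{prop:support}. If $\Delta_f=0$, then $\chi_f=\chi_{f^{(1)}}=q\chi_f$, so again $\chi_f=0$.

Otherwise put $\Pi=N_*(\Delta_f/f(0))$. Then $0<|\Pi|=\delta_f^d<1$ on $Y_f$. It suffices to prove $\chi_f(1+y)=0$ for $1+y\in D(f,\Pi)$. Choose $j$ with $q^j>2d$, and write
\[
f^{(j)}+f^{(j)}(0)\,\Pi^2(1+y)=t^n+b(1+z),\qquad b=f^{(j)}(0)(1+\Pi^2),\quad z\in V_+ .
\]
Put
\[
\varpi=(b/\alpha^n)^{q-1}-1,\qquad z'=\frac z{N_*(1+\Pi^5z/\varpi)},\qquad g=t^n+b(1+z').
\]
The first case below shows that $\varpi\neq0$. Note that $\pi_g=\varpi$.

Suppose $v\in X_*$ and $|\Pi|<1$. Then $\nm{\Delta_f}<|f(0)|$. This forces $|\pi_f|<1$, hence $|f(0)|=r^n$ and $\delta_f^d=|\Pi|$. It follows that $|\varpi|=|\Pi|^2$, $\nm z\leq1$, $\nm{z'-z}\leq|\Pi|^3$ and $\nm{g-f}<r^n$. So $v\in Y_g$ if and only if $v\in Y_f$. In that case $\nm{1+y}=1$, and Lemma \ref{lem:gauss}(iii) gives
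\[
\delta_g=|\Pi|^2=|\varpi|,\qquad \Delta_g\sim1+y .
\]
Suppose $v\in Y_g$ and $|\Pi|\geq1$. Then $\nm{z'}\leq|\varpi/\Pi^5|\leq|\varpi|$, so again $\delta_g=|\varpi|$.

Thus $g$ is standard and comparable with $f$, and $Z(f,g)=Y_f$. Corollary \ref{cor:standard} gives $\chi_g=0$, and \eqref{eq:anti} gives $\chi_f(1+y)=0$.
\end{proof}

\section{Radical extensions}

\begin{lemma}\label{lem:single}
Let $F$ be perfect, let $k$ be a finite field, and let $E=Fk(\alpha)$. Then $K_2(E)\otimes\QQ$ is spanned by $\{F^\times,E^\times\}$.
\end{lemma}

\begin{proof}
For a finite extension $E'/E$, the norm on $K_2$ is rationally surjective and maps $\{F^\times,E'^\times\}$ into $\{F^\times,E^\times\}$. So we may enlarge $k$. Assume that $\mu_m\subset k$ and that $k=\FF_p(\xi^m)$ for some $\xi\in k^\times$. A generator of $k^\times$ has this property once $k$ is large.

Put $\theta=\alpha\xi$ and $q=|k|$. Then $F(\theta)$ contains $\theta^m/a=\xi^m$, so $F(\theta)=E$. Moreover $\theta^q=\alpha^{q-1}\theta$, so $(\varphi x)(\theta)=x(\theta)^q$ for all $x\in F[t]$. Theorem \ref{thm:vanish}, with $n=[E:F]-1$, shows that every symbol on $E$ vanishes. This is the assertion.
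\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BT}]
By induction on $n$ it suffices to treat $n=2$. Frobenius acts on $K_2$ as multiplication by $p^2$, so $K_2\otimes\QQ$ does not change under perfect closure. We may therefore assume that $F$ is perfect. By passing to a limit and using norms as above, we may also assume
\[
E=Fk\bigl(a_1^{1/m},\dots,a_s^{1/m}\bigr),
\]
where $a_i\in F^\times$, $m$ is a power of $\ell$, and $k$ is a finite field containing $\mu_m$.

The group $H=\Gal(E/Fk)$ is abelian. Every $\QQ[H]$-module is therefore the sum of its invariants under the subgroups $H'$ with $H/H'$ cyclic. The $H'$-invariants of $K_2(E)\otimes\QQ$ come from $K_2(E^{H'})\otimes\QQ$. By Kummer theory, $E^{H'}=Fk(a^{1/m})$ for a product $a\in F^\times$ of powers of the $a_i$. Lemma \ref{lem:single} completes the proof.
\end{proof}

Recall the Merkurjev--Suslin theorem \cite{MS}: if a field $E$ contains a primitive $\ell^s$th root of unity, then symbol algebras give an isomorphism of $K_2(E)/\ell^s$ with the $\ell^s$-torsion of $\Br(E)$. If $\mu_{\ell^\infty}\subset E$, it follows that
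\begin{equation}\label{eq:MS}
\Br(E)\{\ell\}\cong K_2(E)\otimes\QQ_\ell/\ZZ_\ell .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Tensoring with $\QQ_\ell/\ZZ_\ell$ kills torsion groups. By Theorem \ref{thm:BT}, the map
\[
F^\times\otimes K^\times\otimes\QQ_\ell/\ZZ_\ell\longrightarrow K_2(K)\otimes\QQ_\ell/\ZZ_\ell
\]
is therefore surjective. It is also zero, since every element of $F^\times$ is an $\ell^s$th power in $K$ for all $s$. By \eqref{eq:MS}, $\Br(K)\{\ell\}=0$.

Since $\mu_\ell\subset K$, this means $H^2(K,\ZZ/\ell)=0$. Inflation embeds $H^2(G_K(\ell),\ZZ/\ell)$ into this group. A pro-$\ell$ group with vanishing $H^2(\,\cdot\,,\ZZ/\ell)$ is free \cite[Ch.~I, \S4]{Se}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cyclic}]
The field $E=F(\mu_\ell)$ contains $\mu_{\ell^\infty}$. By Theorem \ref{thm:BT} and \eqref{eq:MS}, the group $\Br(E)\{\ell\}$ is generated by classes $\psi\cup(c)$ with $\psi\in H^1(E,\QQ_\ell/\ZZ_\ell)$ and $c\in F^\times$. Corestriction to $\Br(F)\{\ell\}$ is surjective, because $[E:F]$ is prime to $\ell$. It maps $\psi\cup(c)$ to the cyclic class $\operatorname{cor}(\psi)\cup(c)$.
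\end{proof}

\appendix
\section{Norm forms}

The following lemmas depend only on Lemma \ref{lem:gauss} and on \eqref{eq:q}. We write $O(\varepsilon)$ for a term of absolute value at most $\varepsilon$.

\begin{lemma}\label{lem:unit}
Let $f$ be irreducible, and let $x\in L_f$ satisfy $N(x)=1$. Then $\varphi(x)/x=U(1+e)$, where $U\in F^\times$ and $\nm e=\nm{e_+}\leq1$ on $X_f$. The same holds for every positive power of $\varphi$.
\end{lemma}

\begin{proof}
Put $w=\varphi(x)/x$, $z=w_+$ and $w'=(1/w)_0$. Write $x=\sum c_it^i$ and $y_i=c_i\alpha^i$. By \eqref{eq:q} and perfectness, $y_i^{(q-1)/n}$ is a well-defined element of $F$. Put
\[
h=\sum_{i=0}^{n-1}y_i^{(q-1)/n}\prod_{k<i}\bigl(1-y_k^{q-1}w'\bigr),\qquad U=N(h+z).
\]
Let $v\in X_f$. Then $\max|y_i|=1$, $\nm w=1$ and $|h|\leq1$. We claim that $|U|=1$ and $U=w_0+O(\nm z)$. This is clear if $\nm z=1$.

Let $\nm z<1$. Then $|w_0|=1$ and $w'=1/w_0+O(\nm z)$. The equation $\varphi(x)=wx$ gives $y_i^q=w_0y_i+O(\nm z)$. So for each $i$, either $|y_i|\leq\nm z$, or $y_i^{q-1}=w_0+O(\nm z)$. If $i$ is the first index of the second kind, then $h=y_i^{(q-1)/n}+O(\nm z)$. Hence $U=h^n+O(\nm z)=w_0+O(\nm z)$, as claimed.

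The element $e=w/U-1$ now has the required property. The last assertion holds because powers of $q$ also satisfy \eqref{eq:q}.
\end{proof}

\begin{lemma}\label{lem:form}
There is a finite set $\Omega\subset\overline{\FF}_p^\times$ with $d\geq2$ elements such that $N_*(x)=\prod_{\xi\in\Omega}x(\alpha\xi)$ lies in $F$ for all $x\in V$, and $|N_*(x)|=\nm x^d$ on $X_*$. Moreover $|N_*(1+x)-1|\leq\nm x$ whenever $\nm x\leq1$.
\end{lemma}

\begin{proof}
Choose a finite field $k\supset\FF_{q^{n!}}$ and $\xi_1\in k$ with $k=\FF_p(\xi_1^m)$. The group $H=\mu_m\rtimes\Gal(k/\FF_p)$ acts on $k$, and the orbit $\Omega=H\xi_1$ is free. The Galois group of $F$ acts on $\alpha k$ through $H$. Hence $N_*$ takes values in $F$. The last assertion is clear from the product formula.

Let $v\in Y_g$, and let $H_v\subset H$ be the image of its decomposition group. By Lemma \ref{lem:gauss}(iii), a root $u$ of $g$ satisfies $|u-\alpha\xi_0|<r$ for some $\xi_0\in k$. The polynomial
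\[
h=\prod_{\xi\in H_v\xi_0}(t-\alpha\xi)
\]
has coefficients in the henselization of $F$, and $|h(u)|<\nm h$. The henselization is an immediate extension of $F$. So some polynomial over $F$ of the same degree satisfies the same inequality. Lemma \ref{lem:gauss}(ii) forces $\deg h\geq n$, and hence $H_v$ has at least $n$ elements.

Suppose $|x(\alpha\xi)|<\nm x$ for some $x\in V$ and $\xi\in\Omega$. Then the same holds for all points of $H_v\xi$. The reduction of $x(\alpha t)$, scaled to be primitive, is then a nonzero polynomial of degree $<n$ with at least $n$ roots. This is impossible.
\end{proof}

\begin{lemma}\label{lem:span}
Suppose $Y_f$ is nonempty, and let $\varpi\in F^\times$ satisfy $|\varpi|<1$ on $Y_f$. Then $D(f,\varpi)$ spans $G(Y_f)$.
\end{lemma}

\begin{proof}
The classes $[x]$ with $N(x)=1$ span $G(Y_f)$. Apply Lemma \ref{lem:unit} to $\varphi^{n!}$. By Lemma \ref{lem:gauss}(iv), we obtain $(q^{n!}-1)[x]=[1+e]$, with $|e_0|\leq\nm{e_+}\leq1$ on $X_f$. We may assume $e_+\neq0$.

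Put $y=-e_0(1/e_+)_+$. Then $\nm y\leq1$ on $X_f$ and $(ey)_0=-e_0$. So $(1+e)(1+y)=1+y'$, where $y'\in V_+$ and $\nm{y'}\leq1$ on $X_f$. Thus $G(Y_f)$ is spanned by elements $1+y$ with $y\in V_+$ and $\nm y\leq1$ on $Y_f$.

Finally, replace $y$ by $y/N_*(1+\varpi y)$. This does not change $[1+y]$, and by Lemma \ref{lem:form} the new element lies in $D(f,\varpi)$.
\end{proof}

\end{document}
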